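\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\Z}{\boldsymbol{Z}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hess}{\operatorname{Hess}}

\title{\uppercase{Parallel hypersurfaces without cuspidal edges: Dupin submanifolds are taut}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that no parallel hypersurface of a properly immersed connected submanifold of Euclidean space has a cuspidal edge if and only if the immersion covers a taut submanifold (Theorem~\ref{thm:main}). In particular, every compact embedded Dupin submanifold is taut, with no assumption on the multiplicities of its principal curvatures. This answers a question left open by the work of Thorbergsson and Pinkall in the 1980s. We also show that every connected Dupin hypersurface is algebraic, with degree bounded in terms of its dimension (Theorem~\ref{thm:alg}). Consequently, compact taut manifolds have finitely many topological types in each dimension.
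\end{abstract}

\section{Introduction}

A wave front issuing from a hypersurface $g:M\to\R^{n+1}$ with unit normal $\xi$ occupies at time $t$ the parallel hypersurface
\[
g^t=g+t\xi .
\]
It becomes singular when $t$ reaches a principal radius of curvature. The singularities are governed by the distance squared functions
\[
\varphi_x:M\to\R,\qquad \varphi_x(p)=\tfrac12|g(p)-x|^2\qquad(x\in\R^{n+1}),
\]
whose study led Porteous \cite{Po} to the notion of a ridge point. For surfaces, Fukui and Hasegawa \cite{FH} gave differential geometric criteria for all the generic singularities of $g^t$. The first of them \cite[Theorem~3.4~(1)]{FH} says that, away from ridges and umbilics, the singularity is a cuspidal edge.

These criteria are local. The first global question is which fronts can avoid the cuspidal edge for all time. The round sphere and the torus of revolution do so. In general, every point has to be a ridge point for every simple principal curvature, and this is the definition of a \emph{Dupin} hypersurface.

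The two examples also have a topological property. They are \emph{taut}: each non-degenerate $\varphi_x$ has as few critical points as the Morse inequalities allow. Pinkall \cite{P2} and Miyaoka \cite{Mi} proved that taut submanifolds are Dupin. Thorbergsson \cite{Th} proved the converse for complete embedded hypersurfaces whose principal curvatures have \emph{constant multiplicities}, and Pinkall \cite{P2} extended this to higher codimension. Constancy of the multiplicities is a strong restriction. It already fails for a tube in $\R^4$ around a torus of revolution in $\R^3$, which is both Dupin and taut. Whether Dupin implies taut in general is a well-known question of the subject (see \cite{Ce,CR1,CR2}), and to our knowledge it has remained open.

The main theorem (Theorem~\ref{thm:main}) answers this question affirmatively, in all dimensions and codimensions. It also applies to immersions, so that a compact Dupin immersion can fail to be an embedding only by covering its image.

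The difficulty lies in the set where the multiplicities change. For a $C^\infty$ hypersurface, this set is a priori only closed and nowhere dense, and the circles of curvature might end on it. We deal with it through algebraicity. Following an idea of Pinkall, Cecil, Chi and Jensen \cite{CCJ} showed that Dupin hypersurfaces with constant multiplicities are algebraic. They used this to answer, in dimensions at most four, Kuiper's question whether taut submanifolds are algebraic, and Chi \cite{Chi} treated all dimensions. In these works tautness is what controls the exceptional set. We instead bound the degree uniformly, and show that the bound by itself carries the equation across the exceptional set. Thus every connected Dupin hypersurface, complete or not, is algebraic of bounded degree (Theorem~\ref{thm:alg}). The finiteness of topological types (Corollary~\ref{cor:finite}) follows.

Once the hypersurface is known to be analytic, we show that a critical point of $\varphi_x$ which is not of Morse--Bott type forces cuspidal edges nearby. So all $\varphi_x$ are Morse--Bott functions, a property which Ozawa \cite{Oz} had derived from tautness. For embedded submanifolds, the last step from this property to tautness is a theorem of Wiesendorf \cite{Wi}. We include a proof of the case that we need, following his method.

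\section{Preliminaries from differential geometry}

Throughout, $g:M\to\R^{n+1}$ is a $C^\infty$ immersion of a connected manifold without boundary, of dimension $m$ with $1\le m\le n$. We regard $T_pM$ as a subspace of $\R^{n+1}$.

\subsection{Principal curvatures and parallel hypersurfaces}
Let $N$ be the unit normal bundle of $g$. It has dimension $n$, and we write its points as $\nu=(p,\xi)$. The \emph{parallel hypersurface} at distance $t\ne0$ is
\[
g^t:N\to\R^{n+1},\qquad g^t(\nu)=g(p)+t\xi .
\]
Let $A_\nu$ be the shape operator of $T_pM$ in the direction $\xi$. Its eigenvalues and eigenspaces are the \emph{principal curvatures} and \emph{principal spaces} at $\nu$. The reciprocals of the positive principal curvatures are the \emph{focal radii} of $\nu$.

Denote by $\hat v\in T_\nu N$ the horizontal lift of $v\in T_pM$ for the normal connection. If $\eta$ is tangent to the fibre of $N\to M$, then
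\begin{equation}\label{eq:dgt}
d\xi(\hat v)=-A_\nu v,\quad d\xi(\eta)=\eta,\quad
dg^t(\hat v)=(I-tA_\nu)v,\quad dg^t(\eta)=t\eta .
\end{equation}
Hence $\xi$ is normal to $g^t$ and $(g^t,\xi)$ is an immersion, that is, $g^t$ is a \emph{front}. It is singular at $\nu$ exactly when $1/t$ is a principal curvature at $\nu$.

\subsection{Ridge points and Dupin submanifolds}
A simple principal curvature $\kappa$ at $\nu$ extends to a smooth function near $\nu$. Let $v$ be its principal vector. We call $\nu$ a \emph{ridge point} for $\kappa$ if $\hat v\kappa=0$ at $\nu$. We say that $g$ is \emph{Dupin} if every $\nu\in N$ is a ridge point for each of its simple principal curvatures.

\begin{remark}
This agrees with Pinkall's definition \cite{P1,P2}. A \emph{curvature surface} is a connected submanifold $S\subset M$, with a parallel unit normal field along it, whose tangent spaces are principal spaces. Pinkall requires the corresponding principal curvature $\kappa$ to be constant on each $S$. For $\dim S=1$ this is our condition. For $\dim S\ge2$ it is automatic, since the Codazzi equation gives $(X\kappa)Y=(Y\kappa)X$ for $X$, $Y$ tangent to $S$.
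\end{remark}

We use the following classical fact (see \cite[Chapter~2]{CR1} or \cite{P1}).

\begin{lemma}\label{lem:round}
Suppose that the principal curvatures of a Dupin hypersurface have constant multiplicities. Then the principal spaces of each principal curvature are tangent to a smooth foliation, whose leaves are immersed as open subsets of round spheres or affine subspaces.
\end{lemma}

On any hypersurface the multiplicities are locally constant on a dense open set, because the number of distinct principal curvatures is bounded and lower semicontinuous.

\subsection{Taut submanifolds}
Suppose that $M$ is properly embedded, so that each $\varphi_x$ is proper. We call $M$ \emph{taut} if, whenever $\varphi_x$ is a Morse function, the number of its critical points of index $i$ in $\{\varphi_x\le c\}$ equals $\dim H_i(\{\varphi_x\le c\};\Z_2)$ for all $i$ and $c$. A compact taut submanifold is tight. Hence, by a theorem of Kuiper, it lies in an affine subspace of dimension at most $m(m+3)/2$ (see \cite{CR1}).

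\section{Singularities of parallel hypersurfaces}

\subsection{Distance squared functions}
A point $p$ is critical for $\varphi_x$ if and only if $x=g(p)+t\xi$ for some $\nu=(p,\xi)\in N$ and $t\in\R$. The Hessian at $p$ is then $I-tA_\nu$.

We say that $\varphi_x$ has an \emph{$A_2$ singularity} at $p$ if the Hessian has a one-dimensional kernel and the third derivative of $\varphi_x$ along a regular curve tangent to the kernel is not zero. This does not depend on the curve. Such a critical point is isolated.

We say that $\varphi_x$ is a \emph{Morse--Bott function} if, near each critical point, the critical set is a submanifold whose dimension is the nullity of the Hessian at that point.

The next lemma reduces local questions to hypersurfaces. Each point of $N$ has a connected neighbourhood $U$ on which $g^\varepsilon$ is an immersion for small $\varepsilon>0$. We call $g^\varepsilon|_U$ a \emph{local tube} of $g$.

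\begin{lemma}\label{lem:tube}
If $g$ is Dupin, then so are its local tubes. If all distance squared functions of the local tubes are Morse--Bott functions, then so are those of $g$.
\end{lemma}

\begin{proof}
By \eqref{eq:dgt}, the principal curvatures of $g^\varepsilon$ are $\kappa/(1-\varepsilon\kappa)$, with principal vectors $\hat v$, and the constant $-1/\varepsilon$ along the fibres. This gives the first assertion.

Let $p_0$ be a degenerate critical point of $\varphi_x$. Then $x=g^t(\nu_0)$ with $t>0$ and $\nu_0$ over $p_0$. Near $p_0$, the map
\[
p\mapsto\bigl(p,(x-g(p))/|x-g(p)|\bigr)
\]
is an embedding into $M\times S^n$. It carries the critical set of $\varphi_x$ onto that of $\frac12|g^\varepsilon-x|^2$ near $\nu_0$. For both functions the nullity is the multiplicity of $1/t$ at $\nu_0$. This gives the second assertion.
\end{proof}

\subsection{A criterion for cuspidal edges}
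A \emph{cuspidal edge} is a map germ which is $\mathcal A$-equivalent to
\[
(u_1,\dots,u_n)\mapsto({u_1}^2,{u_1}^3,u_2,\dots,u_n).
\]

\begin{theorem}[\cite{KRSUY,SUY}]\label{thm:crit}
Let $f$ be a front in $\R^{n+1}$ with unit normal $\xi$, and put $\lambda=\det(f_{u_1},\dots,f_{u_n},\xi)$. A singular point of $f$ is a cuspidal edge if and only if $\ker df$ is spanned there by one vector $\eta$, and $\eta\lambda\ne0$.
\end{theorem}

This yields the following form of \cite[Theorem~3.4~(1)]{FH}.

\begin{lemma}\label{lem:A2}
Let $\nu=(p,\xi)\in N$, $t\ne0$ and $x=g^t(\nu)$. The following are equivalent.
\begin{enumerate}
\item[$(a)$] $g^t$ has a cuspidal edge at $\nu$.
\item[$(b)$] $1/t$ is a simple principal curvature at $\nu$, and $\nu$ is not a ridge point for it.
\item[$(c)$] $\varphi_x$ has an $A_2$ singularity at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each condition implies that $1/t$ is the value at $\nu$ of a simple principal curvature $\kappa$, so we assume this. By \eqref{eq:dgt}, $\ker dg^t$ is spanned by $\hat v$, and $\lambda$ is a non-vanishing multiple of $1-t\kappa$ near $\nu$. Thus (a) and (b) are equivalent by Theorem~\ref{thm:crit}.

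Take $|v|=1$ and follow the integral curve of $\hat v$ through $\nu$. Let $\gamma$ be the corresponding curve on $g(M)$. Then $\xi'=-\kappa\gamma'$ and $\langle\xi,\gamma''\rangle=\kappa$, whence $\langle\xi,\gamma'''\rangle=\kappa'$. The third derivative of $\frac12|\gamma-x|^2$ at the initial point is therefore $\langle\gamma-x,\gamma'''\rangle=-t\kappa'$. Thus (b) and (c) are equivalent.
\end{proof}

\subsection{Parallel hypersurfaces without cuspidal edges}
We can now state the results.

\begin{theorem}\label{thm:main}
Let $g:M\to\R^{n+1}$ be a proper $C^\infty$ immersion of a connected manifold of dimension $m$, where $1\le m\le n$. The following are equivalent.
\begin{enumerate}
\item[$(1)$] No parallel hypersurface $g^t$ has a cuspidal edge.
\item[$(2)$] $g$ is Dupin.
\item[$(3)$] Every distance squared function $\varphi_x$ is a Morse--Bott function.
\item[$(4)$] $g(M)$ is a taut embedded submanifold, and $g:M\to g(M)$ is a finite covering.
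\end{enumerate}
The conditions $(1)$, $(2)$ and $(3)$ are equivalent even if $g$ is not proper.
\end{theorem}

\begin{theorem}\label{thm:alg}
For each $n$ there is an integer $d(n)$ with the following property. Let $g:M\to\R^{n+1}$ be a connected $C^\infty$ Dupin hypersurface, not necessarily complete. Then $P\circ g=0$ for an irreducible polynomial $P$ of degree at most $d(n)$, and $dP\ne0$ at $g(p)$ for a dense set of $p\in M$. Moreover, $g$ is locally an embedding onto a real analytic hypersurface.
\end{theorem}

We prove Theorem~\ref{thm:alg} in Section~\ref{sec:alg} and Theorem~\ref{thm:main} in Section~\ref{sec:proof}. They have the following consequence.

\begin{corollary}\label{cor:finite}
Up to homeomorphisms of $\R^{n+1}$, there are only finitely many compact connected embedded Dupin submanifolds of $\R^{n+1}$. For each $m$, only finitely many homeomorphism types of compact connected $m$-manifolds have a taut embedding in some Euclidean space.
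\end{corollary}

\begin{proof}
We use Hardt's theorem \cite[Theorem~9.3.2]{BCR}: if $B$ and $S\subset B\times\R^{n+1}$ are semialgebraic, then $B$ has a finite semialgebraic partition such that the pair $(B\times\R^{n+1},S)$ is semialgebraically trivial over each part. For the first assertion it is thus enough to show that all the submanifolds in question occur as fibres of finitely many such families.

Let $T$ be a compact connected embedded Dupin hypersurface, let $P$ be as in Theorem~\ref{thm:alg}, and put $V_P=\{P=0,\ dP\ne0\}$. The set $T\cap V_P$ is dense in $T$, and it is open and closed in the hypersurface $V_P$. So $T$ is the closure of a union of components of $V_P$. By Hardt's theorem, as $P$ ranges over the polynomials of degree at most $d(n)$, the components of $V_P$ form finitely many semialgebraic families. The same then holds for the closures of their unions.

If $M$ has codimension at least two, its tube $T=g^\varepsilon(N)$ is, for small $\varepsilon$, a hypersurface of the kind just considered. We recover $M$ as the set of points whose distance to $T$ equals $\varepsilon$ and is attained more than once. This description is semialgebraic in $\varepsilon$ and the parameters of $T$, which proves the first assertion. The second follows from the first, Theorem~\ref{thm:main} and Kuiper's bound $m(m+3)/2$.
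\end{proof}

\begin{remark}
Finite coverings of a torus of revolution show that the covering in (4) cannot be omitted. Both the Dupin condition and tautness are preserved by stereographic projection, so compact connected embedded Dupin submanifolds of spheres are also taut.
\end{remark}

\section{Algebraicity of Dupin hypersurfaces}\label{sec:alg}

In this section $m=n$. A \emph{Nash function} is a semialgebraic analytic function on an open semialgebraic set. Derivatives and composites of Nash functions are Nash functions, and a semialgebraic $C^\infty$ function is analytic \cite[Sections~2.9 and~8.1]{BCR}.

\subsection{A bound for the degree}
As in \cite{CCJ}, we sweep out the hypersurface by successive circles of curvature. We do so by formulas which are independent of the hypersurface.

\begin{proposition}\label{prop:degree}
There is an integer $d(n)$ such that every point of a Dupin hypersurface in $\R^{n+1}$ with constant multiplicities has a neighbourhood on which a non-zero polynomial of degree at most $d(n)$ vanishes.
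\end{proposition}

\begin{proof}
We first consider an arbitrary graph $g(u)=(u,f(u))$, with principal curvatures $\kappa_1\le\dots\le\kappa_n$. Let $J^k$ be the space of $k$-jets $j^kf(u)$, with the point $u$ included among the coordinates.

Fix $1\le a\le b\le n$. Consider the open semialgebraic subset of $J^2$ where $\kappa_{a-1}<\kappa_a$ and $\kappa_b<\kappa_{b+1}$, with $\kappa_0=-\infty$ and $\kappa_{n+1}=\infty$. On this set the orthogonal projection $\Pi_{ab}$ of $\R^{n+1}$ onto the sum of the principal spaces of $\kappa_a,\dots,\kappa_b$ is a Nash function of the $2$-jet. For $e\in\R^{n+1}$ and $s\in\R$, put
\begin{equation}\label{eq:circle}
X=\Pi_{ab}\,e,\qquad H=\frac{(I-\Pi_{ab})D_XX}{|X|^2},\qquad
c=g+\frac{sX+\frac12s^2|X|^2H}{1+\frac14s^2|X|^2|H|^2},
\end{equation}
where $D_X$ is the derivative along the tangent field $X$. Where $X\ne0$, the point $c$ is a Nash function of $(j^3f(u),e,s)$. As $s$ varies, it runs along the circle or line through $g(u)$ with initial velocity $X$ and curvature vector $H$.

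Write $c=(c',c'')\in\R^n\times\R$, and fix $e$ and $s$. Where $\det(\partial c'/\partial u)\ne0$, which includes the case $s=0$, the map $u\mapsto c$ locally parametrizes the graph of $c''\circ(c')^{-1}$. By the chain rule, for $k\ge1$ the $k$-jet of this function at $c'(u)$ has the form
\[
T^k_{ab}\bigl(j^{k+3}f(u),e,s\bigr),
\]
where $T^k_{ab}$ is a Nash map from an open semialgebraic subset of $J^{k+3}\times\R^{n+1}\times\R$ to $J^k$. This map depends only on $n$, $k$, $a$ and $b$.

Now suppose that the graph is Dupin with constant multiplicities, and that $\kappa_a=\dots=\kappa_b$ has multiplicity $b-a+1$. By Lemma~\ref{lem:round}, for small $s$ the curve \eqref{eq:circle} follows a geodesic of the round leaf through $g(u)$. So it lies on the graph of $f$, locally uniformly in $u$. Hence $c''\circ(c')^{-1}=f$, and
\begin{equation}\label{eq:transport}
j^kf(c'(u))=T^k_{ab}\bigl(j^{k+3}f(u),e,s\bigr).
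\end{equation}

Choose an orthonormal basis $e_1,\dots,e_n$ of principal vectors at a point $u_0$, and let $(a_j,b_j)$ be the pair of indices belonging to $e_j$. Starting from $u_0$, perform the moves \eqref{eq:circle} with data $(a_j,b_j,e_j,s_j)$ for $j=1,\dots,n$ in turn. The derivative of the end point with respect to $s_j$ at $s_1=\dots=s_n=0$ is $e_j$. So the end points fill a neighbourhood of $g(u_0)$ in the hypersurface. Applying \eqref{eq:transport} $n$ times, we find that the end point is
\[
\Psi(\theta;s_1,\dots,s_n),\qquad\theta=\bigl(j^{3n+1}f(u_0),e_1,\dots,e_n\bigr),
\]
where $\Psi$ is a semialgebraic map which depends only on $n$ and the pairs $(a_j,b_j)$.

By the Tarski--Seidenberg theorem, the set of all pairs $(\theta,\Psi(\theta;s_1,\dots,s_n))$ is described by sign conditions on finitely many polynomials $Q_l(\theta,x)$. Its fibre over any $\theta$ has dimension at most $n$, hence has no interior point in $\R^{n+1}$. The fibre therefore lies in the zero set of the product of those $Q_l(\theta,\cdot)$ which are not identically zero. The degree of this product is at most $\sum_l\deg Q_l$. Since there are finitely many choices of the pairs $(a_j,b_j)$, we obtain $d(n)$.
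\end{proof}

\subsection{A criterion for algebraicity}
A smooth function is \emph{flat} at a point if its Taylor series there is zero. For a hypersurface $g$ and $p\in M$, put
\[
I_p=\{P\in\R[x_1,\dots,x_{n+1}]\ ;\ P\circ g\text{ is flat at }p\}.
\]

\begin{proposition}\label{prop:continue}
Let $g:M\to\R^{n+1}$ be a connected $C^\infty$ hypersurface. Suppose that, for a dense set of $p\in M$, the ideal $I_p$ contains a non-zero polynomial of degree at most $d$. Then there is an irreducible polynomial $P$ of degree at most $d$ such that $I_p=(P)$ for all $p\in M$.
\end{proposition}

\begin{proof}
Let $V_j$ be the space of polynomials of degree at most $j$. Since its unit sphere is compact, the set of $p$ with $I_p\cap V_j\ne0$ is closed. In particular $I_p\cap V_d\ne0$ for all $p$.

The ideal $I_p$ is prime, being the kernel of a homomorphism into a ring of formal power series. The quotient by $I_p$ has transcendence degree at least $n$, because $n$ of the functions $x_j\circ g$ are local coordinates. So $I_p$ has height one, and is generated by an irreducible polynomial $P_p$. The function $\ell(p)=\deg P_p$ is at most $d$, and it is lower semicontinuous by the first paragraph.

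We claim that $I_p$ is locally constant on any open set where $\ell$ is constant. In local coordinates $u$, define linear forms on $V_\ell$ by
\[
L_\alpha(u)P=\partial^\alpha(P\circ g)(u),
\]
where $\alpha$ runs over all multi-indices. Their common kernel is the line $\R P_u$. Choose $\dim V_\ell-1$ of them which are independent at a given point. They remain independent nearby, and so they still cut out $\R P_u$. Hence we may take $P_u$ to depend smoothly on $u$. Differentiate the identity $L_\alpha(u)P_u=0$ with respect to $u_j$. Since $\partial L_\alpha/\partial u_j$ is again one of our linear forms, we obtain
\[
L_\alpha(u)\frac{\partial P_u}{\partial u_j}=0\qquad\text{for all }\alpha.
\]
Thus $\partial P_u/\partial u_j\in\R P_u$, and the line $\R P_u$ is locally constant, as claimed.

Let $S$ be the closed set of points near which $I_p$ is not constant, and suppose that $S\ne\emptyset$. Choose $p_0\in S$ at which $\ell|_S$ is largest, and a connected open neighbourhood $U$ of $p_0$ on which $\ell\ge\ell(p_0)$. Then $\ell=\ell(p_0)$ on $S\cap U$. If $p\in U\setminus S$, the component of $U\setminus S$ containing $p$ has a boundary point $p_1\in S\cap U$. The function $P_p\circ g$ vanishes on this component, so it is flat at $p_1$. Therefore $P_{p_1}$ divides the irreducible polynomial $P_p$, and $\ell(p)=\ell(p_1)=\ell(p_0)$.

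So $\ell$ is constant on $U$, and the claim contradicts $p_0\in S$. Hence $S=\emptyset$, and the result follows because $M$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:alg}$]
Propositions~\ref{prop:degree} and~\ref{prop:continue} give an irreducible $P$ of degree at most $d(n)$ with $I_p=(P)$ for all $p$. In particular $P\circ g=0$. A non-zero partial derivative of $P$ belongs to no $I_p$, so it does not vanish on any open subset of $M$.

Write the hypersurface locally as the graph of a $C^\infty$ function $f$ on a ball. Outside a nowhere dense algebraic subset, the ball consists of finitely many connected open semialgebraic sets, over each of which $\{P=0\}$ is a finite disjoint union of continuous semialgebraic graphs. Over each of these sets the graph of $f$ is one of them. Taking closures, we see that $f$ is semialgebraic. Being $C^\infty$, it is analytic.
\end{proof}

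\section{Singularities of $\varphi_x$ and tautness}\label{sec:proof}

\subsection{The Morse--Bott property}

\begin{proposition}\label{prop:MB}
If $g$ is Dupin, then every $\varphi_x$ is a Morse--Bott function.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:tube} we may assume that $m=n$. Near a degenerate critical point of $\varphi_{x_0}$, write $g$ in Monge form
\[
g(u)=(u,f(u)),\qquad f(u)=\tfrac12\sum k_i{u_i}^2+O(|u|^3),\qquad x_0=(0,t_0),
\]
with $t_0\ne0$. By Theorem~\ref{thm:alg}, $f$ is analytic. Split $u=(y,w)$, where $y\in\R^k$ consists of the coordinates with $k_i=1/t_0$. Thus $k$ is the nullity of the Hessian.

Put $\psi_s=\varphi_{x_0}-sf$. For $x=(\beta,0,t_0+s)\in\R^k\times\R^{n-k}\times\R$ we have
\begin{equation}\label{eq:family}
\varphi_x(u)=\psi_s(u)-\langle\beta,y\rangle+\text{constant}.
\end{equation}
The origin is a critical point of each $\psi_s$. The Hessian there is diagonal, and its $w$-block is invertible for small $s$. So the equation $\partial\psi_s/\partial w=0$ has an analytic solution $w=W(y,s)$, with $W(y,s)=O(|y|^2)$. Put
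\[
F(y,s)=\psi_s(y,W(y,s))-\psi_0(0).
\]
Then
\begin{equation}\label{eq:F}
F(y,0)=O(|y|^3),\qquad
\frac{\partial F}{\partial s}=-f(y,W(y,s))=-\frac{|y|^2}{2t_0}+O(|y|^3).
\end{equation}
It suffices to show that $F(y,0)$ is identically zero. For then the critical set of $\varphi_{x_0}$ near the origin is the $k$-dimensional graph of $W(\cdot,0)$.

Suppose not. By analyticity, $F(y,0)$ has a non-zero homogeneous term $h$ of lowest degree $l\ge3$. It follows from \eqref{eq:F} that, as $\varepsilon\to+0$,
\begin{equation}\label{eq:limit}
F_\varepsilon(\eta,\tau):=\varepsilon^{-l}F(\varepsilon\eta,\,t_0\varepsilon^{l-2}\tau)
\longrightarrow h(\eta)-\frac{\tau}{2}|\eta|^2,
\end{equation}
locally uniformly with all derivatives.

Let $e$ be a point of the unit sphere of $\R^k$ at which $|h|$ is largest, and put $a=h(e)\ne0$. Then $h(\eta)/a\le|\eta|^l$, with equality along the ray through $e$. Hence $e$ is an eigenvector of $a^{-1}\Hess h(e)$ with eigenvalue $l(l-1)$, while the eigenvalues on $e^\perp$ are at most $l$. Since $l\ge3$, the number $\tau_0=l(l-1)a$ is a \emph{simple} eigenvalue of $\Hess h(e)$. Moreover, the third derivative of $h$ at $e$ in the direction $e$ is
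\[
l(l-1)(l-2)a\ne0.
\]

At $\eta=e$, exactly one eigenvalue of the Hessian of the limit in \eqref{eq:limit} vanishes for $\tau=\tau_0$, and it changes sign there. So for small $\varepsilon$ there is $\tau_\varepsilon$, tending to $\tau_0$, such that $\Hess_\eta F_\varepsilon(e,\tau_\varepsilon)$ has a one-dimensional kernel. This kernel tends to $\R e$. Hence the third derivative of $F_\varepsilon$ along it is not zero for small $\varepsilon$.

Put $y_1=\varepsilon e$, $s=t_0\varepsilon^{l-2}\tau_\varepsilon$ and $\beta=(\partial F/\partial y)(y_1,s)$. Then $F(y,s)-\langle\beta,y\rangle$ has an $A_2$ singularity at $y_1$. Up to a constant, this function is obtained from \eqref{eq:family} by eliminating the non-degenerate variables $w$. So $\varphi_x$ has an $A_2$ singularity at $(y_1,W(y_1,s))$. By Lemma~\ref{lem:A2}, this contradicts the Dupin condition.
\end{proof}

\subsection{Cycles of broken normals}
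In this subsection $M\subset\R^{n+1}$ is properly embedded, and every $\varphi_x$ is a Morse--Bott function. We prove the Euclidean case of Wiesendorf's theorem \cite{Wi}. The spaces of broken normals below go back to Bott and Samelson \cite{BS} and were used in \cite{Th}. They need not be manifolds here, and the idea of treating them by sheaf cohomology is taken from \cite{Wi}.

\begin{proposition}\label{prop:taut}
Under these assumptions, $M$ is taut.
\end{proposition}

Let $\nu=(p,\xi)\in N$, $t>0$ and $x=g^t(\nu)$. Let $E(\nu,t)\subset T_pM$ be the sum of the principal spaces of the focal radii less than $t$. Its dimension $i(\nu,t)$ is the index of $\varphi_x$ at $p$.

Let $C(\nu,t)$ be the component of the critical set of $\varphi_x$ which contains $p$. It is a compact manifold on the sphere of radius $t$ about $x$, and its dimension is the multiplicity of $1/t$ at $\nu$. We regard it as a submanifold of $N$ by $p'\mapsto(p',(x-p')/t)$. The nullity is constant on $C(\nu,t)$. Hence $i(\cdot,t)$ is constant there, and the spaces $E(\cdot,t)$ form a vector bundle over it.

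For fixed $t$, the relation $\nu'\in C(\nu,t)$ is an equivalence relation. It is also closed in $(\nu',\nu,t)$, because a Hausdorff limit of connected sets of critical points is a connected set of critical points of the limit function.

A \emph{broken normal} for $(\nu,t)$ is a step function $\sigma:[0,t]\to N$ which equals $\nu$ near $t$ and satisfies
\[
\sigma(s-0)\in C(\sigma(s+0),s)
\]
at each of its finitely many jumps $s\in(0,t)$. We ignore the values at the jumps. Let $Z(\nu,t)$ be the set of broken normals, with the $L^1$ metric, and let $\ev(\sigma)\in M$ be the base point of $\sigma(0)$.

The curve $s\mapsto g^s(\sigma(s))$ is a continuous polygon of unit speed from $\ev(\sigma)$ to $x$. If $\ev(\sigma)=p$, the polygon is straight, and so $\sigma$ is the constant $\nu$.

The base points of all the values $\sigma(s)$ lie within distance $t$ of $x$, so the values lie in a compact subset of $N$. A jump time $s$ is a focal radius of $\sigma(s+0)$. Hence the jump times lie in a compact subinterval of $(0,t)$ which is independent of $\sigma$, and $\ev$ is continuous. The function $i(\sigma(s),s)$ is non-decreasing in $s$ and increases at each jump, so there are at most $m$ jumps. Any sequence in $Z(\nu,t)$ thus has a subsequence whose jump times and values converge. The limit is a broken normal, even if jumps merge, by the two properties of the relation above. Therefore $Z(\nu,t)$ is compact.

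Let $\Pi$ be the orthogonal projection of $\R^{n+1}$ onto $E(\nu,t)$. Suppose that $\sigma$ has no jump after the time $r<t$, and put $\delta=\ev(\sigma)-p$. Then $|\delta-r\xi|\le r$. Since $A_\nu\le1/t$ on the orthogonal complement of $E(\nu,t)$ in $T_pM$, we have
\[
|\delta|^2\le2r\langle\delta,\xi\rangle
\le r\|A_\nu\|\,|\Pi\delta|^2+\frac rt|\delta|^2+O(|\delta|^3).
\]
Consequently
\begin{equation}\label{eq:cone}
|\delta|\le K|\Pi\delta|\qquad\text{if $|\delta|$ is small.}
\end{equation}
For fixed $r$ and $t$, the constants can be taken uniform for $\nu$ in a compact set. In particular, the constant $\nu$ is an isolated zero of the map
\[
e:Z(\nu,t)\to E(\nu,t),\qquad e(\sigma)=\Pi(\ev(\sigma)-p).
\]

We use sheaf cohomology with coefficients in $\Z_2$ (see \cite{Br}). Suppose that a section of a vector bundle of rank $i$, defined near a closed subset $S$ of a compact metric space $Z$, vanishes exactly on $S$. It pulls the Thom class back to a class supported on $S$. We call the image of this class in $H^i(Z)$ the \emph{class of the zero set} $S$. It is natural, it is multiplicative under direct sums, and it is unchanged by homotopies which keep the zero set fixed near $S$. Let $\omega(\nu,t)$ be the class of the isolated zero $\nu$ of $e$.

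\begin{lemma}\label{lem:cycle}
Put $Z=Z(\nu,t)$ and $i=i(\nu,t)$. Then $H^j(Z)=0$ for $j>i$, and $H^i(Z)\cong\Z_2$ is generated by $\omega(\nu,t)$.
\end{lemma}

\begin{proof}
We use induction on $i$. If $i=0$, then $Z$ is a point. Otherwise let $r$ be the largest focal radius of $\nu$ less than $t$. Put $C=C(\nu,r)$, $k=\dim C\ge1$ and $i'=i-k$. Let $E'$ be the bundle $E(\cdot,r)$ over $C$, which has rank $i'$.

By compactness and the constancy of the index, there is $r'<r$ such that no point of $C$ has a focal radius in $(r',r)$. So each $\sigma\in Z$ is constant on $(r',r)$, and
\[
\pi:Z\to C,\qquad\pi(\sigma)=\sigma(r-0),
\]
is continuous. Its fibre over $\nu'$ is $Z(\nu',r)$.

The maps $e$ of the fibres form a section $e'$ of $\pi^*E'$. Consider the set of broken normals which are constant on $[0,r)$. By \eqref{eq:cone}, applied with $(r',r)$ in place of $(r,t)$, the section $e'$ has no other zeros near this set. Let $\theta\in H^{i'}(Z)$ be the class of this zero set. It restricts to $\omega(\nu',r)$ on each fibre.

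By the induction hypothesis and proper base change, $R^j\pi_*\Z_2=0$ for $j>i'$, and $\theta$ defines an isomorphism from the constant sheaf $\Z_2$ to $R^{i'}\pi_*\Z_2$. Since $C$ is a compact connected $k$-manifold, the Leray spectral sequence shows that $H^j(Z)=0$ for $j>i$, and that
\[
\Z_2\cong H^k(C)\to H^i(Z),\qquad\alpha\mapsto\pi^*\alpha\cup\theta,
\]
is an isomorphism.

It remains to identify the generator. We have $E(\nu,t)=T_pC\oplus E'_\nu$. Let $\Pi_1$ and $\Pi_2$ be the orthogonal projections onto the two summands. Let $p'$ be the base point of $\pi(\sigma)$, and put $a=p'-p$ and $\delta=\ev(\sigma)-p'$. Near $\nu$, the map $\Pi_1a$ is a chart of $C$, and $\Pi_2$ trivializes $E'$. So the generator of $H^i(Z)$ is the class of the isolated zero $\nu$ of
\[
\tilde e=(\Pi_1a,\ \Pi_2e'),\qquad\text{whereas}\qquad
e=(\Pi_1a+\Pi_1\delta,\ \Pi_2a+\Pi_2\delta).
\]
For $\sigma$ near the constant $\nu$ we have
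\[
|a|\le2|\Pi_1a|,\quad\Pi_2a=O(|a|^2),\quad
\Pi_2e'=\Pi_2\delta+O(|a||\delta|),\quad|\delta|\le2K|\Pi_2\delta|,
\]
the last by \eqref{eq:cone}. At a zero of a convex combination of $e$ and $\tilde e$, the first component therefore gives $|a|\le2|\delta|$, and the second gives $|\delta|=O(|a|^2+|a||\delta|)$. Near $\nu$ this forces $a=\delta=0$, that is, $\sigma\equiv\nu$. Hence $e$ and $\tilde e$ define the same class.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop:taut}$]
Let $\varphi_x$ be a Morse function, and let $p_1,\dots,p_l$ be its critical points on a level $c=t^2/2>0$. Write $x=g^t(\nu_j)$ with $t>0$ and $\nu_j$ over $p_j$. Put $X=\{\varphi_x\le c\}$ and $X'=X\setminus\{p_1,\dots,p_l\}$.

By Morse theory, $X'$ is homotopy equivalent to $\{\varphi_x\le c-\varepsilon\}$ for small $\varepsilon>0$, and $H^*(X,X')$ has a basis $\alpha_1,\dots,\alpha_l$ with $\deg\alpha_j=i(\nu_j,t)$. The class $\alpha_j$ is supported at $p_j$. It is the pull-back of the Thom class by the projection of a neighbourhood of $p_j$ onto the negative space $E(\nu_j,t)$.

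The map $\ev:Z(\nu_j,t)\to X$ reaches the level $c$ only for a straight polygon, that is, only at the constant $\nu_j$. So it pulls the image of $\alpha_j$ in $H^*(X)$ back to $\omega(\nu_j,t)\ne0$, and the images of the other basis elements back to zero. Hence $H^*(X,X')\to H^*(X)$ is injective. By the exact sequence of the pair, each critical point of index $i$ raises the $i$-th Betti number by one. This is trivially true on the level $0$ as well. Therefore $M$ is taut.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
If $\hat v\kappa\ne0$ at some point, then there are nearby points where also $\kappa\ne0$. So (1) and (2) are equivalent by Lemma~\ref{lem:A2}. Proposition~\ref{prop:MB} shows that (2) implies (3). A Morse--Bott function has no $A_2$ singularity, so (3) implies (1). None of this uses properness.

That (4) implies (1) is known \cite{Mi,P2}, and we recall the reason. We may assume that $g$ is an embedding. Suppose that $\varphi_x$ has an $A_2$ singularity at $p$. The family of distance squared functions unfolds it versally. So for an open set of $x'$ accumulating at $x$, it splits into two non-degenerate critical points, which can be cancelled by changing $\varphi_{x'}$ near $p$. Choose such an $x'$ with $\varphi_{x'}$ a Morse function. After the cancellation, the Morse inequalities on a large sublevel set contradict tautness.

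Finally we assume (2) and (3), and prove (4). By Lemma~\ref{lem:tube} and Theorem~\ref{thm:alg}, the local tubes of $g$ are analytic. On a local tube, the map $y\mapsto y-\varepsilon\xi(y)$ is analytic of constant rank $m$. Hence $g$ embeds a neighbourhood of each $p\in M$ onto an analytic submanifold. We call the germ of this submanifold at $g(p)$ the \emph{sheet} of $p$.

Identify two points of $M$ if they have the same sheet. This relation is closed. Indeed, the sheets of a limit pair are tangent, so they are analytic graphs over a common ball, and they agree on an open set. The quotient is therefore a Hausdorff manifold, and the quotient map is a proper local diffeomorphism, hence a finite covering. Replacing $M$ by the quotient, we may assume that distinct points have distinct sheets. We shall show that $g$ is then injective.

By properness and analyticity, the set
\[
\Sigma=\{p\in M\ ;\ g(p)=g(p')\text{ for some }p'\ne p\}
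\]
is closed and nowhere dense. Apply the theorems of Sard and Baire to the normal exponential map. For a dense set of $x$, we find that $\varphi_x$ is a Morse function with no critical point in $\Sigma$.

Fix such an $x$, and let $p$ be a critical point of index one, with $x=g^t(\nu)$ and $t>0$. Then $\nu$ has exactly one focal radius $r<t$, and it is simple. By (3), the component $C$ of $p$ in the critical set of $\varphi_{g^r(\nu)}$ is a simple closed curve, tangent at $p$ to the negative space of $\varphi_x$. Its image lies on the sphere of radius $r$ about $g^r(\nu)$. Apart from the point $g(p)$, this sphere is inside the open ball of radius $t$ about $x$. Since $p\notin\Sigma$, we have $\varphi_x<\varphi_x(p)$ on the arc $C\setminus\{p\}$. So both ends of the $1$-cell at $p$ are attached to the same component of $\{\varphi_x<\varphi_x(p)\}$.

It follows that distinct components of the sublevel sets of $\varphi_x$ never merge. As $M$ is connected, $\varphi_x$ has only one local minimum. On the other hand, if $g(p)=g(p')$ with $p\ne p'$, then $p$ and $p'$ are non-degenerate minima of $\varphi_{g(p)}$, and both persist for all $x$ near $g(p)$. This is a contradiction.

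Hence $g$ is a proper embedding, and its image is taut by Proposition~\ref{prop:taut}.
\end{proof}

\end{document}
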